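\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,microtype}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbb I}
\newcommand{\aA}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\dd}{\textup d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\bit}{bit}
\DeclareMathOperator{\lip}{Lip}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

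\title{A phase transition for the white-forced complex Ginzburg--Landau equation on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The damped complex Ginzburg--Landau equation on the real line is exponentially mixing under a non-degenerate noise that decays at infinity. We show that this can fail for a spatially homogeneous noise. We consider the equation driven by a space-time white noise and a space-time periodic force, and determine exactly the parameters for which the stationary measure of the period map is unique for every such force. Uniqueness holds if the nonlinearity is monotone. In all other cases, whatever the damping, the viscosity and the noise intensity, there is an open set of forces with several stationary measures and with laws oscillating at a prescribed multiple of the period. For the cubic equation, the threshold is $|\im\alpha|=\sqrt3\,\re\alpha$. The proof shows that the noisy equation can simulate any cellular automaton with an arbitrarily small rate of faults, and applies this to the fault-tolerant automaton of G\'acs.

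\medskip
\noindent
{\bf AMS subject classifications:} 35Q56, 35R60, 37B15, 37L40, 60H15, 82C26

\medskip
\noindent
{\bf Keywords:} Complex Ginzburg--Landau equation, homogeneous noise, non-uniqueness of stationary measure, positive rates conjecture, cellular automata
\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

On a bounded domain, a dissipative PDE with a sufficiently non-degenerate random force usually forgets its initial state; see the book~\cite{KS12}. Nersesyan and Zhao~\cite{NZ24} extended this principle to the damped complex Ginzburg--Landau (CGL) equation on the real line, for a noise that decays at infinity. Their theorem requires no relation between the damping, the viscosity and the nonlinearity. They also pointed out that the methods available for space-time homogeneous noises do not cover the CGL equation. We study here the basic example of such a noise:
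\begin{equation}\label{CGL}
\begin{cases}
\partial_tu+au-\nu\partial_{xx}u+\alpha|u|^qu=h(t,x)+\sigma\xi(t,x),\quad x\in\R,\\
u|_{t=0}=u_0 .
\end{cases}
\end{equation}
The parameters satisfy
\[
\nu=\nu_1+i\nu_2,\quad \alpha=\alpha_1+i\alpha_2,\qquad a,\sigma,\nu_1,\alpha_1>0,\qquad q\in(0,4),
\]
and the real and imaginary parts of $\xi$ are independent space-time white noises. The force $h$ belongs to the space $\CC_{P,L}$ of continuous functions $\R^2\to\C$ that are $P$-periodic in $t$ and $L$-periodic in $x$, with the supremum norm. The problem is well-posed in the separable Banach space
\[
X:=\Big\{u\in C(\R;\C):\lim_{|x|\to\infty}\langle x\rangle^{-1/q}u(x)=0\Big\},\qquad
\|u\|_X:=\sup_{x}\,\langle x\rangle^{-1/q}|u(x)|,
\]
where $\langle x\rangle:=(1+x^2)^{1/2}$, and $\{u(nP)\}_{n\ge0}$ is a Markov chain in $X$. By a stationary measure we mean a stationary probability measure of this chain. Our main result is the following dichotomy.

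\begin{maintheorem}
Let $a,\sigma,\nu,\alpha,q$ be as above.
\begin{itemize}
\item[\rm(i)] Assume that $q|\alpha_2|\le2\sqrt{q+1}\,\alpha_1$. Then for any $P,L>0$ and $h\in\CC_{P,L}$ there is a unique stationary measure $\mu$, and there are $C,c>0$ such that
\[
\Big|\E f(u(nP))-\int_Xf\,\dd\mu\Big|\le C\|f\|_{\lip}\,e^{-cn},\qquad n\ge1,
\]
for any $u_0\in X$ and any bounded Lipschitz function $f:X\to\R$.
\item[\rm(ii)] Assume that
\begin{equation}\label{N}
q|\alpha_2|>2\sqrt{q+1}\,\alpha_1,
\end{equation}
and let $m\ge2$ be an integer. Then there are $P,L>0$ and a non-empty open set $\OO\subset\CC_{P,L}$ such that, for any $h\in\OO$, there are two distinct stationary measures, both invariant under the translation by $L$. Moreover, there is an initial law for which the law of $u(nP)$ is periodic in $n$ with minimal period $m$.
\end{itemize}
\end{maintheorem}

The new statement is (ii). Assertion (i) follows from the classical monotonicity of the nonlinearity (see~\cite{OY02}), and shows that condition~\eqref{N} is sharp. In (ii), the damping and the noise may be arbitrarily strong, and $\nu$ may be real. The proof works equally for $a\le0$. Since $\OO$ is open, $h$ can be taken to be a trigonometric polynomial. Thus the theorem of~\cite{NZ24} has no analogue for a homogeneous noise that is valid for all periodic forces. Let us also state the limits of the result. The forces in $\OO$ are large, are adapted to the parameters, and depend on time. We do not know whether uniqueness can fail for a time-independent force, in particular for $h=0$.

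The approach of~\cite{NZ24} has been developed for the Navier--Stokes system in the plane~\cite{NZ24b} and in a pipe~\cite{Z26}, and for the Schr\"odinger equation~\cite{NP26}. For Ginzburg--Landau equations with a homogeneous noise, stationary measures were constructed in~\cite{EH01,R02}. Uniqueness in infinite volume is known mainly in the presence of a special structure or of a small parameter. Examples are the Burgers equation~\cite{BCK14,BL19,DGR21}, for a fixed mean velocity, and the $\Phi^4_3$ model at high temperature~\cite{DHYZ25}.

In higher dimensions, phase transitions are an expected obstruction to uniqueness. In dimension one, they are absent from equilibrium systems with short-range interactions, and the positive rates conjecture asserted the same for all noisy finite-range particle systems. It was refuted by G\'acs~\cite{G86,G01}, who built a cellular automaton with an infinite hierarchy of error-correcting mechanisms (see also~\cite{Gr01}). We use his theorem as a black box. We are not aware of an earlier proof of such a phase transition for a classical stochastic PDE on the line with a short-range non-degenerate noise.

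The closest work is that of Machado, Zhuang, Yao and Zaletel~\cite{MZYZ23}. They proposed to simulate cellular automata by periodically driven lattices of Langevin oscillators, and observed that the automaton of G\'acs would then give period multiplication in dimension one. Their interaction potential is designed for the purpose. They checked the required bound on the faults numerically and left its proof open. Computation in deterministic fluid equations, with a designed metric or force, is studied in~\cite{CMPP21,O26}.

The proof of (ii) rests on Theorem~\ref{T:sim}: under~\eqref{N}, equation~\eqref{CGL} simulates any one-dimensional cellular automaton, with faults as rare as one wishes in the sense of G\'acs. There are three difficulties. First, the equation is given, and one additive force must act correctly on all configurations at once. We use large forces on short time intervals, as in Agrachev--Sarychev control theory~\cite{AS05}, to apply a threshold function to the solution at every point. Between these intervals, diffusion carries information from a cell to its neighbours. Second, the noise is unbounded, and it can leave a cell in a state that represents no symbol. By connectedness, no continuous deterministic dynamics can repair all such states. We let the nonlinear damping reduce their size, and the noise itself decide the symbol. Third, the theorem of G\'acs requires faults to be unlikely \emph{conditionally on the past}, whereas a damaged cell makes further faults likely. For this reason, we read the symbols from a resampled copy of the noise, which does not reveal where the damage is.

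Section~\ref{S:1} reduces (ii) to a local statement about one period of the force. Section~\ref{S:2} constructs the threshold operations, and Section~\ref{S:3} proves the local statement. The Appendix contains the local estimates, the well-posedness, assertion~(i), and the resampling lemma.

\subsubsection*{Notation}

We write $F(z):=|z|^qz$ and $\LL:=\nu\partial_{xx}-a$. The kernel of $e^{t\LL}$ is
\[
G_t(x):=e^{-at}(4\pi\nu t)^{-1/2}e^{-x^2/(4\nu t)},\qquad G:=G_1.
\]
We fix $\gamma:=1/5$. For a function $f$ on a subset $Q$ of $\R$ or $\R^2$,
\[
\|f\|_{\gamma,Q}:=\sup_Q|f|+\sup\big\{|f(z)-f(z')|/|z-z'|^\gamma:\ z,z'\in Q,\ 0<|z-z'|\le1\big\}.
\]
The norm $\|f\|_{\lip}$ is the sum of the supremum norm and the Lipschitz constant. The indicator function of a set $\Gamma$ is $\I_\Gamma$, and $H:=\I_{(0,\infty)}$. The law of a random variable $\zeta$ is $\mathscr D(\zeta)$. The letters $C,c$ denote positive constants that may change from line to line.

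\section{Main result and construction of an embedded automaton}\label{S:1}

If $u$ solves~\eqref{CGL} and $\lambda>0$, then $\lambda^{2/q}u(\lambda^2t,\lambda x)$ solves the same equation with $(a,\sigma,h)$ replaced by
\begin{equation}\label{scale}
\big(\lambda^2a,\ \lambda^{2/q+1/2}\sigma,\ \lambda^{2/q+2}h(\lambda^2t,\lambda x)\big)
\end{equation}
and with another white noise. Hence we assume from now on that $|a|\le1$ and $0<\sigma\le1$, and we are free to take $\sigma$ small.

For an interval $J\subset\R$, let
\[
Z^J(t,x):=\int_0^t\int_JG_{t-s}(x-y)\,\xi(\dd s,\dd y).
\]
By the Kolmogorov criterion,
\begin{equation}\label{Zmom}
\sup_{J,x}\ \E\|Z^J\|^k_{\gamma,[0,1]\times[x,x+2]}<\infty\qquad\text{for any }k\ge1.
\end{equation}
A solution of~\eqref{CGL} is a continuous function $u$, with $\|u(t)\|_X$ locally bounded, such that $v=u-\sigma Z^\R$ satisfies
\begin{equation}\label{veq}
\partial_tv=\LL v-\alpha F(u)+h
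\end{equation}
in the sense of distributions. Then $v=u-\sigma Z^J$ satisfies~\eqref{veq} for $x$ in the interior of $J$. The same is true if the convolution is started at a later time. Our pathwise estimates use only this local form of the equation, so they hold whatever the noise does outside $J$. The next result is proved in the Appendix.

\begin{proposition}\label{P:wp}
For any $h\in\CC_{P,L}$ and $u_0\in X$, problem~\eqref{CGL} has a unique solution, and the chain $\{u(nP)\}$ is Feller. For any $t_0>0$ and $k\ge1$,
\begin{equation}\label{umom}
\sup\big\{\E\|u(t)\|^k_{\gamma,[x,x+1]}:\ t\ge t_0,\ x\in\R,\ u_0\in X\big\}<\infty .
\end{equation}
In particular, the laws of $u(t,\cdot+x)$ with $t\ge t_0$, $x\in\R$, $u_0\in X$ form a tight family. Existence and uniqueness also hold with $\xi\I_J$ in place of $\xi$.
\end{proposition}

A cellular automaton is a map $\tau:\aA^3\to\aA$, where $\aA$ is a finite set. It acts on configurations $s\in\aA^\Z$ by $\tau(s)(j):=\tau(s(j-1),s(j),s(j+1))$. A random sequence of configurations $\{s_n\}_{n\ge0}$ is a \emph{$p$-perturbation} of $\tau$ if
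\begin{equation}\label{pert}
\pP\big\{s_{n+1}(j)\ne\tau(s_n)(j)\text{ for all }j\in S\ \big|\ s_0,\dots,s_n\big\}\le p^{|S|}
\end{equation}
for any $n\ge0$ and any finite $S\subset\Z$. The sequence need not be Markov. We use the following theorem from~\cite{G01}. It is the main discrete-time result of that paper, where the property is called remembering a field. See also~\cite[Section~2.2]{MST25} for this class of perturbations.

\begin{theorem}[G\'acs]\label{T:Gacs}
There are a cellular automaton $\tau_G:\aA_G^3\to\aA_G$, a number $p_G>0$, a map $\bit:\aA_G\to\{0,1\}$, and configurations $s^{(0)},s^{(1)}$ such that any $p_G$-perturbation of $\tau_G$ issued from $s^{(b)}$ satisfies
\[
\pP\{\bit(s_n(j))=b\}\ge2/3\qquad\text{for all }n\ge0,\ j\in\Z .
\]
\end{theorem}

A \emph{code} of period $L$ is a family of closed sets $V_j(s)\subset X$, $j\in\Z$, $s\in\aA$, with three properties: $V_j(s)\cap V_j(s')=\varnothing$ for $s\ne s'$; the set $V_{j+4}(s)$ is the translate of $V_j(s)$ by $L$; and $\bigcap_jV_j(s(j))\ne\varnothing$ for any $s\in\aA^\Z$.

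\begin{theorem}\label{T:sim}
Assume~\eqref{N}. For any cellular automaton $\tau$ and any $p>0$, there are $P,L>0$, a non-empty open set $\OO\subset\CC_{P,L}$, and a code of period $L$ with the following property. If $h\in\OO$, $s_0\in\aA^\Z$, and $u_0\in\bigcap_jV_j(s_0(j))$, then the solution of~\eqref{CGL} can be coupled with a $p$-perturbation $\{s_n\}$ of $\tau$ issued from $s_0$ in such a way that
\[
\pP\{u(nP)\in V_j(s_n(j))\}\ge1-p\qquad\text{for all }n\ge0,\ j\in\Z .
\]
\end{theorem}

\begin{proof}[Proof of Main Theorem (ii)]
Let $\aA:=\aA_G^{\Z/m\Z}$, so that a configuration consists of $m$ layers. Let $\tau$ apply $\tau_G$ to each layer and then move layer $i$ to position $i+1$. If $\{s_n\}$ is a $p$-perturbation of $\tau$, then for each $i$ the layers $i+n$ of $s_n$, $n\ge0$, form a $p$-perturbation of $\tau_G$. We apply Theorem~\ref{T:sim} with $p=\min(p_G,1/15)$. For $b=0,1$, let $U_b$ be the union of the sets $V_0(s)$ over the symbols $s$ whose layer $0$ has bit $b$. These sets are closed and disjoint. By Theorem~\ref{T:Gacs},
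\begin{equation}\label{35}
\pP\{u(nP,\cdot+kL)\in U_b\}\ge3/5\qquad\text{for all }k\in\Z,
\end{equation}
provided that the layer $-n$ of $s_0$ is $s^{(b)}$.

Let all the layers of $s_0$ be equal to $s^{(b)}$. By Proposition~\ref{P:wp}, the measures $N^{-2}\sum_{n,k=1}^N\mathscr D(u(nP,\cdot+kL))$ have a limit point $\mu_b$, which is stationary and invariant under the translation by $L$. Since $U_b$ is closed, \eqref{35} gives $\mu_b(U_b)\ge3/5$. Hence $\mu_0\ne\mu_1$.

Now let layer $0$ of $s_0$ be $s^{(1)}$ and the other layers be $s^{(0)}$. A limit point $\mu$ of $N^{-1}\sum_{n=1}^N\mathscr D(u(nmP))$ is invariant under $m$ steps of the chain, and $\mu(U_1)\ge3/5$. By~\eqref{35} and the Feller property, its images after $1,\dots,m-1$ steps give mass at least $3/5$ to $U_0$. So they differ from $\mu$.
\end{proof}

\noindent\textit{Scheme of the proof of Theorem~\ref{T:sim}.} We divide the line into cells $I_j:=[\ell j-\ell/2,\ell j+\ell/2]$ and denote by $\xi_j$ the restriction of the noise to $[0,P]\times I_j$. The next theorem, proved in Section~\ref{S:3}, describes one period. It is essential that it applies to every initial state. The symbol $*$ stands for a failure.

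\begin{theorem}\label{T:loc}
Assume~\eqref{N}. For any $\tau$ and $p_0>0$ there is $\sigma_0>0$ such that, if $\sigma\le\sigma_0$ and $|a|\le1$, then there are $\ell,P>0$, an integer $r\ge1$, a non-empty open set $\OO\subset\CC_{P,4\ell}$, and a code of period $4\ell$ with the following property. For any $h\in\OO$ and $j\in\Z$, there is a measurable function $O_j$ of $u_0$ and $(\xi_i)_{|i-j|\le r}$, with values in $\aA\cup\{*\}$, such that for any $u_0\in X$:
\begin{itemize}
\item[\rm(a)] $\pP\{O_j=*\}\le p_0^r$;
\item[\rm(b)] $u(P)\in V_j(O_j)$ almost surely on $\{O_j\ne*\}$;
\item[\rm(c)] if $u_0\in V_i(s(i))$ for $|i-j|\le r$, then $O_j$ takes only the values $\tau(s)(j)$ and~$*$.
\end{itemize}
\end{theorem}

We combine it with the following lemma, proved in the Appendix.

\begin{lemma}\label{L:res}
Let $\zeta=(\zeta_k)_{k\in\Z}$ be independent random elements of standard Borel spaces. Let $B_k$ be measurable sets of sequences, depending only on the coordinates $k-1,k,k+1$, such that $\pP\{\zeta\in B_k\}\le\beta^4$, where $0<\beta<1/3$. Then, using auxiliary independent randomness, one can construct a sequence $\zeta'$ which almost surely belongs to none of the $B_k$, and such that the set $E:=\{k:\zeta'_k\ne\zeta_k\}$ satisfies
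\[
\pP\{S\subset E\mid\zeta'\}\le(3\beta)^{|S|}\qquad\text{for any finite }S\subset\Z .
\]
\end{lemma}

\noindent\textit{Construction of the process $\{s_n\}$.} By~\eqref{scale}, we may assume that Theorem~\ref{T:loc} applies with a small $p_0$. We group the indices into blocks $\{j:kr\le j<(k+1)r\}$, $k\in\Z$. Let $\mathcal G_n$ be the $\sigma$-algebra generated by the noise and the auxiliary randomness of the first $n$ periods.

In the $n$-th period, we argue conditionally on $\mathcal G_{n-1}$ and use the functions $O_j$ with initial state $u((n-1)P)$. Let $\zeta_k$ be the noise of this period in the cells of block $k$, and let $B_k$ be the set where $O_j=*$ for some $j$ in that block. Its probability is at most $rp_0^r\le\beta^4$, where $\beta:=(2p_0)^{r/4}$. Lemma~\ref{L:res}, whose construction is measurable in the initial state, provides a sequence $\zeta'$ and a set $E_n$. We define
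\[
s_n(j):=O_j\big(u((n-1)P),\zeta'\big)\in\aA,\qquad\mathcal H_n:=\mathcal G_{n-1}\vee\sigma(\zeta'),
\]
and put $E_0:=\varnothing$. The solution $u$ is still driven by the original noise. The configurations $s_0,\dots,s_n$ are $\mathcal H_n$-measurable, and $\pP\{S\subset E_n\mid\mathcal H_n\}\le(3\beta)^{|S|}$.

Let $j$ belong to block $k$. If $E_n$ does not meet $[k-1,k+1]$, then $O_j$ has the same value for $\zeta$ and $\zeta'$, and (b) gives $u(nP)\in V_j(s_n(j))$. This fails with probability at most $9\beta\le9(2p_0)^{1/4}$. If $E_n$ does not meet $[k-2,k+2]$, then $u(nP)\in V_i(s_n(i))$ for $|i-j|\le r$, and (c) gives $s_{n+1}(j)=\tau(s_n)(j)$.

A finite set $S\subset\Z$ meets at least $|S|/(5r)$ blocks whose indices are congruent modulo $5$. The corresponding intervals $[k-2,k+2]$ are disjoint, and the event in~\eqref{pert} requires $E_n$ to meet each of them. Its probability given $\mathcal H_n$ is therefore at most
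\[
(15\beta)^{|S|/(5r)}\le\big(15^{1/5}(2p_0)^{1/20}\big)^{|S|}.
\]
For small $p_0$, this proves Theorem~\ref{T:sim}.\qed

\section{Pointwise control of solutions}\label{S:2}

In this section, \eqref{N} is assumed, the numbers $L,a,\sigma$ are fixed, and ``periodic'' means $L$-periodic in $x$. We identify $\C$ with $\R^2$. The map $F$ is of class $C^1$, and
\begin{equation}\label{DF}
\alpha DF(z)y=|z|^q\Big(A_0y+A_1\frac{z^2}{|z|^2}\bar y\Big),\qquad A_0:=\Big(1+\frac q2\Big)\alpha,\quad A_1:=\frac q2\alpha .
\end{equation}
We always have $|A_1|<|A_0|$ and $\re A_0>0$. Condition~\eqref{N} is equivalent to
\begin{equation}\label{N2}
\re A_0<|A_1|.
\end{equation}

\begin{definition}\label{D:gate}
A continuous periodic map $\Psi:\R\times\C\to\C$ is a \emph{gate} if, for any $R>R'>0$ and $\Lambda,\delta>0$, there are $T,\Lambda'>0$ and a continuous periodic force $h_0$ on $[0,T]\times\R$, vanishing near $t=0$ and $t=T$, with the following property. Let $J\supset J'$ be any concentric intervals of radii $R$ and $R'$. Then there is an event of probability at least $1-\delta$, determined by the noise in $[0,T]\times J$, on which any solution with $|h-h_0|\le1$ and $\|u(0)\|_{\gamma,J}\le\Lambda$ satisfies
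\[
\sup_{x\in J'}|u(T,x)-\Psi(x,u(0,x))|\le\delta,\qquad\|u(T)\|_{\gamma,J'}\le\Lambda'.
\]
\end{definition}

A limit of gates, uniform on the sets $\R\times\{|z|\le\Lambda\}$, is again a gate. The aim of this section is the following result.

\begin{proposition}\label{P:gate}
There are $C_*,n_*>0$, depending only on $\alpha$ and $q$, with the following property. For any $\delta,\Lambda>0$, there is $S=S_{\delta,\Lambda}\in C^1(\R;\R)$, independent of $L,a,\sigma$, such that
\begin{gather}
|S(y)|\le C_*,\qquad|S'(y)|\le C_{\delta,\Lambda}(1+|y|)^{n_*}\qquad\text{for }y\in\R,\label{S1}\\
|S(y)-H(y)|\le\delta\qquad\text{for }\delta\le|y|\le\Lambda,\label{S2}
\end{gather}
and such that the map $(x,z)\mapsto c(x)S\big(\re(\bar dz)-\theta(x)\big)+b(x)$ is a gate for any $d\in\C\setminus\{0\}$ and any smooth real periodic functions $b,c,\theta$.
\end{proposition}

\subsection{Large forces on short time intervals}

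A \emph{control} is a smooth periodic function $U:[0,T]\times\R\to\C$ vanishing near $s=0$ and $s=T$. For $\vartheta\in[0,1]$, put
\[
N(U,\vartheta,y):=-\alpha\int_0^1DF(U+\lambda\vartheta y)y\,\dd\lambda .
\]
Thus $N(U,0,y)=-\alpha DF(U)y$, and $N(U,\vartheta,y)=-\alpha\vartheta^{-1}(F(U+\vartheta y)-F(U))$ for $\vartheta>0$. For $\vartheta\in\{0,1\}$, let $\Phi^\vartheta(x,\cdot)$ be the time-$T$ map of the ODE
\begin{equation}\label{ode}
\dot y=N(U(s,x),\vartheta,y).
\end{equation}
Its solutions are global: the equation is linear for $\vartheta=0$, and large values of $|y|$ decrease for $\vartheta=1$. If $U$ is only piecewise smooth in $s$, we can turn it into a control by cutting it off near $0$, $T$ and the jump times. By Gronwall's inequality, this changes $\Phi^\vartheta$ arbitrarily little, uniformly in $x$ and in bounded $y$.

\begin{lemma}\label{L:fast}
Let $U$ be a control, $b$ a smooth periodic function, and $\vartheta\in\{0,1\}$. For $A\ge1$, put $k:=A^\vartheta$ and $T_A:=A^{-q}T$. There are continuous periodic forces $h_A$, vanishing near $t=0$ and $t=T_A$, with the following property. Let $J\supset J'$ be concentric intervals of radii $R>R'$, and let $u$ be a solution such that
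\[
|h-h_A|\le1,\qquad\sup_J|u(0)-kf|\le k/A,\qquad\|f\|_{\gamma,J}\le\Lambda
\]
for some function $f$. Then, on the event $\Gamma_A:=\{\|Z^J\|_{\gamma,[0,T_A]\times J}\le T_A^{-\gamma/2}\}$,
\[
\sup_{x\in J'}\big|u(T_A,x)-b(x)-k\Phi^\vartheta(x,f(x))\big|\le k\,o(1),\qquad\|u(T_A)\|_{\gamma,J'}\le\Lambda_A .
\]
Here $o(1)\to0$ and $\pP(\Gamma_A)\to1$ as $A\to\infty$. These convergences and the constant $\Lambda_A$ are uniform in $u$, $f$, $h$ and the position of $J$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\chi$ be a smooth function equal to $0$ near $s=0$ and to $1$ near $s=T$, and let
\[
B(t,x):=AU(A^qt,x)+\chi(A^qt)b(x).
\]
The function $\partial_tB-\LL B+\alpha F(B)$ is $O(A^{q+1})$. It is $O(1)$ near the ends of $[0,T_A]$, where $U=0$ and $\chi$ is constant. We define $h_A$ by cutting it off there. Then
\[
\partial_tB=\LL B-\alpha F(B)+h+O(1).
\]
By~\eqref{Zmom}, $\pP(\Gamma_A)\to1$. On $\Gamma_A$ we have $|Z^J|\le T_A^{\gamma/2}=o(1)$ in $[0,T_A]\times J$. Lemma~\ref{L:ap} gives the H\"older bound for $u(T_A)$. It also gives $|u|\le CA$ for $t\le T_A$ in a fixed neighbourhood of $J'$.

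\emph{Step 2.} Fix $x_1\in J'$, and let $\tilde y(s)$ solve~\eqref{ode} at $x=x_1$ with $\tilde y(0)=f(x_1)$. For $s\in[0,T]$ and $|x|\le A^{q/4}$, set
\[
y(s,x):=k^{-1}(u-B-\sigma Z^J)(A^{-q}s,\ x_1+A^{-q/2}x).
\]
Since $F$ is homogeneous,
\[
\partial_sy-\nu\partial_{xx}y=-aA^{-q}y+N\big(B/A,\ k/A,\ y+\sigma Z^J/k\big)+O(A^{-q}).
\]
The quantities $u/A$, $B/A$ and $k\tilde y/A$ are bounded. Hence the middle term differs from $N(B/A,k/A,\tilde y)$ by at most $C|y-\tilde y|+o(1)$. Furthermore, $k/A\to\vartheta$, $B/A=U(s,x_1)+o(1)$, and $DF$ is continuous, so that $N(B/A,k/A,\tilde y)=\partial_s\tilde y+o(1)$. Thus $w:=y-\tilde y$ satisfies
\[
|\partial_sw-\nu\partial_{xx}w|\le C|w|+o(1),\qquad|w(0,\cdot)|\le o(1),\qquad|w|\le CA .
\]
Lemma~\ref{L:gr} yields $|w(T,0)|\le o(1)+CA\exp(-cA^{q/2})=o(1)$. As $B(T_A)=b$, this is the required estimate at $x_1$.
\end{proof}

\subsection{Affine gates}

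\begin{lemma}\label{L:aff}
Let $c_0,d\in\C\setminus\{0\}$, and let $c,b$ be smooth periodic functions, with $c$ real. Then $(x,z)\mapsto c_0c(x)\re(\bar dz)+b(x)$ is a gate.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:fast} with $\vartheta=0$, the map $\Phi^0+b$ is a gate for any control. So it suffices to approximate $c_0c(x)\re(\bar dz)$ by linear maps $\Phi^0$ associated with piecewise smooth functions $U$. By~\eqref{N2}, the circle $\{A_0+A_1e^{i\chi}:\chi\in\R\}$ crosses the imaginary axis transversally at a point $-i\omega_0$. We have $\omega_0\ne0$, because $|A_1|<|A_0|$.

\emph{Step 1: projection.} Take $U=e^{i(\omega_0s+\psi)}$ and write $y=Uy_1$. By~\eqref{DF}, equation~\eqref{ode} becomes
\[
\dot y_1=-(i\omega_0+A_0)y_1-A_1\bar y_1 .
\]
The right-hand side has determinant $|i\omega_0+A_0|^2-|A_1|^2=0$ and trace $-2\re A_0<0$. Its flow therefore converges to a projection $\Pi$ of rank one. As $T\to\infty$ along the multiples of $2\pi/|\omega_0|$, the map $\Phi^0$ converges to $z\mapsto e^{i\psi}\Pi(e^{-i\psi}z)$. For a suitable $\psi$, this limit has the form $z\mapsto e_1\re(\bar dz)$ with $e_1\ne0$.

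\emph{Step 2: steering.} By transversality, the map $(\varrho,\chi)\mapsto-\varrho(A_0+A_1e^{i\chi})$, with $\varrho>0$ and $\chi$ in a small interval, is a diffeomorphism onto an open sector $\Sigma$ containing the ray $i\omega_0(0,\infty)$. For $\e>0$, we can write
\[
c_0(c(x)+i\e)=e_1e^{\zeta(x)}
\]
with a smooth periodic $\zeta$. After adding a multiple of $2\pi i$, the function $\zeta$ takes values in $\Sigma$. So $\zeta=-\varrho(A_0+A_1e^{i\chi})$ with smooth periodic $\varrho$ and $\chi$. Put
\[
U(s,x):=\varrho(x)^{1/q}\exp i\big(\arg e_1+s\im\zeta(x)+\chi(x)/2\big),\qquad s\in[0,1].
\]
For $y=e_1e^{s\zeta}$, we have $U^2\bar y/|U|^2=e^{i\chi}y$. Hence $y$ solves~\eqref{ode}, and the time-one map sends $e_1$ to $c_0(c(x)+i\e)$. We concatenate the controls of Steps~1 and~2, let $T\to\infty$, and then let $\e\to0$.
\end{proof}

\subsection{Threshold gates}

Let $\omega:=-\im A_0\ne0$. For $U=e^{i\omega s}$ and $\vartheta=1$, the substitution $y=e^{i\omega s}(z-1)$ transforms~\eqref{ode} into
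\begin{equation}\label{V}
\dot z=V(z):=-i\omega z-\alpha F(z)+i\omega+\alpha .
\end{equation}
For $q=2$, this is a variant of the usual model of optical bistability. Let $\phi_s$ be its flow. From $\frac{\dd}{\dd s}|z|\le-\alpha_1|z|^{q+1}+C$ we get
\begin{equation}\label{down}
|\phi_s(z)|^q\le C+C\min(s^{-1},|z|^q),\qquad s>0 .
\end{equation}

\begin{lemma}\label{L:bi}
The point $1$ is a saddle for~\eqref{V}. If $e_0$ is its unstable eigenvector, then there are $y_0>0$ and two distinct sinks $z_\pm$ such that $\phi_s(1+ye_0)\to z_\pm$ as $s\to\infty$ for $0<\pm y\le y_0$.
\end{lemma}

\begin{proof}
With $\varrho=|z|^q$, formula~\eqref{DF} gives
\[
\operatorname{div}V=-2\varrho\re A_0,\qquad\det DV=\Delta(\varrho):=|i\omega+A_0\varrho|^2-|A_1|^2\varrho^2 .
\]
The quadratic polynomial $\Delta$ is positive at $0$ and at infinity, and $\Delta(1)<0$ by~\eqref{N2}. The equilibria are in one-to-one correspondence with the positive solutions of $g(\varrho)=g(1)$, where $g(\varrho):=\varrho^{2/q}|i\omega+\alpha\varrho|^2$. A computation gives $g'(\varrho)=\frac2q\varrho^{2/q-1}\Delta(\varrho)$. Since $g(0)=0$ and $g(\infty)=\infty$, there are exactly three solutions. The middle one is $\varrho=1$, and $\Delta>0$ at the other two. So the equilibria are the saddle $1$ and two sinks.

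The flow strictly decreases area, hence it has no invariant Jordan curve. In particular, there are no periodic or homoclinic orbits. By~\eqref{down} and the Poincar\'e--Bendixson theorem, each of the two unstable branches of the saddle converges to a sink. These sinks are distinct, since otherwise the branches would form an invariant Jordan curve. For small $y\ne0$, the point $1+ye_0$ lies on the side of the local stable manifold given by the sign of $y$. Its orbit follows the corresponding branch into the basin of the sink.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:gate}]
\emph{Step 1.} Let $l:\C\to\R$ be a real-affine function with $l(z_-)=0$ and $l(z_+)=1$. We put $e_1:=y_0e_0/\Lambda$ and
\[
S(y):=l\big(\phi_T(1+ye_1)\big),
\]
where $T\ge1$ is a multiple of $2\pi/|\omega|$. Convergence to a sink is uniform on compact subsets of its basin, so~\eqref{S2} holds for large $T$. The first bound in~\eqref{S1} follows from~\eqref{down}. So does the second, since
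\[
\log\|D\phi_T(z)\|\le C\int_0^T(1+|\phi_s(z)|^q)\,\dd s\le CT+C\log(1+|z|).
\]

\emph{Step 2.} Fix the data of Definition~\ref{D:gate}, and choose two intermediate intervals between $J$ and $J'$. The function
\[
f(x):=e_1\big(\re(\bar du(0,x))-\theta(x)\big)
\]
has a bounded norm $\|f\|_{\gamma,J}$. We choose a control, obtained by cutting off $e^{i\omega s}$, for which $\Phi^1(x,y)$ is close to $\phi_T(1+y)-1$ on the range of $f$. Then we fix a large $A$ and apply three forces in succession, shrinking the interval each time.

The first force realizes the affine gate $z\mapsto Ae_1(\re(\bar dz)-\theta(x))$ with accuracy at most $1$. The resulting state differs from $Af$ by at most $1$. The second force is given by Lemma~\ref{L:fast} with $\vartheta=1$ and $b=0$. After it, $1+u/A$ is as close to $\phi_T(1+f)$ as we wish, and the H\"older norm of $u$ is at most $\Lambda_A$. The third force realizes the affine gate $z\mapsto c(x)\,l(1+z/A)+b(x)$ for inputs of norm at most $\Lambda_A$. The final state is as close as we wish to
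\[
c\,l(\phi_T(1+f))+b=c\,S\big(\re(\bar du(0))-\theta\big)+b .
\]
The three exceptional events have arbitrarily small probabilities, and they depend only on the noise in $J$.
\end{proof}

\section{Proof of Theorem~\ref{T:loc}}\label{S:3}

We may assume that $\aA=\{0,\dots,K-1\}$ with $K\ge2$. We define $\e$ by $\sigma=\e^{16+19/q}$, and set
\[
\kappa:=\sigma/\e,\qquad\rho:=\e^{15},\qquad n:=\lceil|\log\e|^{2/3}\rceil,\qquad r:=3n .
\]
Here $\kappa$ is the size of a signal, and $\rho$ is the width of the window that carries it. As $\e\to0$,
\begin{equation}\label{par}
(\kappa/\rho)^{q+1}=\kappa\e^4,\qquad\e^{1/r}\to0,\qquad e^{-cn^2}=o(\e^k)\quad\text{for any }c,k>0 .
\end{equation}
In this section, $\e$ is sufficiently small, and the constants do not depend on $\e$ or on $a\in[-1,1]$. We write $W:=u/\kappa$, so that the noise in the equation for $W$ has intensity~$\e$.

\subsection{The code}

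We fix smooth non-negative functions $\varphi^0_k$, $0\le k<K^3$, with unit integrals and disjoint supports in $(-1,1)$. We put
\[
\varphi_k(x):=\rho^{-1}\varphi_k^0(x/\rho),\qquad C_1:=2K^5(1+C_*)\big(1+\max_k\sup\varphi^0_k\big).
\]
Let $w_j:=1$ for $j\equiv0,1\pmod4$ and $w_j:=K$ otherwise. Then $\{w_{j-1},w_{j+1}\}=\{1,K\}$ for all $j$.

For any $\ell\ge1$, there is a unit vector $d\in\C$ such that the numbers $g_i:=\re(\bar dG(i\ell))$ satisfy $|g_i|\ge|G(i\ell)|/2$ for $i=0,1$. Indeed, one can take a bisector of the lines spanned by $G(0)$ and $G(\ell)$. Since $|G|$ is a Gaussian, we can fix $\ell$ so large that
\begin{equation}\label{ell}
|g_0|\ge K^2|g_1|,\qquad2C_1\sum_{i\ge2}|G(i\ell)|\le|g_1|/16 .
\end{equation}
To a triple $\mathbf s=(s_-,s_0,s_+)\in\aA^3$ we associate the number
\[
y_j(\mathbf s):=g_0w_js_0+g_1(w_{j-1}s_-+w_{j+1}s_+).
\]
The last bracket is an integer in $[0,K^2-1]$ that determines $s_-$ and $s_+$. By~\eqref{ell}, the $K^3$ numbers $y_j(\mathbf s)$ are therefore at distance at least $|g_1|$ from each other. Let $\theta_{j,k}$, $1\le k<K^3$, be the midpoints between consecutive ones. If $y\in\R$ is not one of these thresholds, we denote by $D_j(y)$ the triple $\mathbf s$ for which $y_j(\mathbf s)$ is nearest to $y$.

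Let $I_j^\rho:=[\ell j-\rho,\ell j+\rho]$, and let $\delta_0\in(0,1/2)$ be given by the next lemma. A function $W$ is \emph{confined} in cell $j$ if
\[
\sup_{I_j}|W|\le C_1/\rho,\qquad\int_{I_j}|W|\,\dd x\le C_1,\qquad\int_{I_j\setminus I_j^\rho}|W|\,\dd x\le\delta_0 .
\]
It \emph{carries} the symbol $s$ in cell $j$ if, in addition, $|\int_{I_j}W\dd x-w_js|\le\delta_0$. Let $V_j(s)$ be the set of $u\in X$ such that $u/\kappa$ carries $s$ in cell $j$. This is a code of period $4\ell$. Indeed, the function $\kappa\sum_jw_js(j)\varphi_0(\cdot-\ell j)$ belongs to $\bigcap_jV_j(s(j))$, and the other properties are clear.

\begin{lemma}\label{L:read}
There are $C_2,\delta_0>0$ with the following property. Let $J$ be a union of cells, in each of which $W$ is confined. Then $G*(W\I_J)$ and its derivative are bounded by $C_2$. If the cells $j-1,j,j+1$ lie in $J$ and carry the triple $\mathbf s$, then
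\[
\big|\re\big(\bar d\,G*(W\I_J)(x)\big)-y_j(\mathbf s)\big|\le|g_1|/8\qquad\text{for }x\in I_j^\rho .
\]
\end{lemma}

\begin{proof}
The first claim follows from the bound on $\int_{I_i}|W|$ and the decay of $G$ and $G'$. For $x\in I_j^\rho$, confinement gives
\[
G*(W\I_J)(x)=\sum_{I_i\subset J}G(\ell(j-i))\int_{I_i}W\dd x+O(\rho+\delta_0).
\]
By~\eqref{ell}, the terms with $|i-j|\ge2$ contribute at most $|g_1|/16$. In the other three, we replace the integral by $w_i$ times the symbol, with an error $O(\delta_0)$. It remains to take $\delta_0$ small.
\end{proof}

The next lemma shows that the unforced evolution of a signal is almost linear, regardless of the state of distant cells.

\begin{lemma}\label{L:lin}
Let $J\subset J_0$ be bounded intervals. Assume that $|h|\le\kappa\e^4$ and $\e|Z^{J_0}|\le1$ on $[0,1]\times J$, and that $|W(0)|\le2C_1/\rho$ on $J$. Then
\[
\big|W(1,x)-G*(W(0)\I_J)(x)-\e Z^{J_0}(1,x)\big|\le\e^3
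\]
for any $x$ at distance at least $n$ from $\R\setminus J$.
\end{lemma}

\begin{proof}
Let $Y(t):=G_t*(u(0)\I_J)+\sigma Z^{J_0}(t)$ and $v:=u-Y$. Then $|Y|\le C\kappa/\rho\le1$ on $[0,1]\times J$, and $v(0)=0$ in the interior of $J$. By Lemma~\ref{L:ap}, $|v|\le C$ at distance at least $1$ from $\R\setminus J$. In that region, \eqref{veq} and~\eqref{par} give
\[
|\partial_tv-\nu\partial_{xx}v|\le C|v|+C|Y|^{q+1}+|h|\le C|v|+C\kappa\e^4 .
\]
Lemma~\ref{L:gr} implies that $|v(1,x)|\le C(\kappa\e^4+e^{-cn^2})\le\kappa\e^3$.
\end{proof}

\subsection{One period of the force}

A period consists of two rounds. The first one preserves the symbols and confines an arbitrary state. The second one applies $\tau$ and resolves the cells that carry no symbol.

Let $\tau_1(s_-,s_0,s_+):=s_0$ and $\tau_2:=\tau$. For $i=1,2$, we write
\[
w_j\tau_i(D_j(y))=c^i_{j,0}+\sum_{k\ge1}c^i_{j,k}H(y-\theta_{j,k}),\qquad|c^i_{j,k}|\le K^2 .
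\]
We fix constants $\Lambda_0\ge C_2+2+\max|\theta_{j,k}|$ and $0<\delta_1\le\min(|g_1|/4,\delta_0/K^5)$, and put $\delta_2:=\e^2$. With $S_i:=S_{\delta_i,\Lambda_0}$ from Proposition~\ref{P:gate}, let
\[
\Psi_i(x,z):=\sum_{j\in\Z}\Big(c^i_{j,0}\varphi_0(x-\ell j)+\sum_{k\ge1}c^i_{j,k}\varphi_k(x-\ell j)\,S_i\big(\re(\bar dz)-\theta_{j,k}\big)\Big).
\]
We shall use three properties of these maps.
\begin{itemize}
\item[\bf(A)] For any function $W$, the function $\Psi_i(\cdot,W)$ vanishes outside the windows $I_j^\rho$, is bounded by $C_1/(2\rho)$, and has $L^1$-norm at most $C_1/2$ in each cell.
\item[\bf(B)] Let $y\in\R$. Assume that, for all $k$ and all $x\in I_j^\rho$, the number $\re(\bar dW(x))-\theta_{j,k}$ has the sign of $y-\theta_{j,k}$ and its modulus lies in $[\delta_i,\Lambda_0]$. Then
\[
\Big|\int_{I_j}\Psi_i(x,W(x))\,\dd x-w_j\tau_i(D_j(y))\Big|\le K^5\delta_i .
\]
\item[\bf(C)] The map $(x,z)\mapsto\kappa\Psi_i(x,z/\kappa)$ is a gate with $L=4\ell$.
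\end{itemize}
The first two follow from~\eqref{S1} and~\eqref{S2}. For the third, we apply Proposition~\ref{P:gate} with a smooth periodic function $\theta$ equal to $\theta_{j,k}$ on the support of $\varphi_k(\cdot-\ell j)$.

\smallskip
\emph{Step 1: the force.} For $j\in\Z$, let $J_k$ be the union of the cells $I_i$ with $|i-j|\le kn$, where $k=1,2,3$. By Lemma~\ref{L:ap}, there is a constant $\Lambda$ such that
\begin{equation}\label{hol}
\|u(1)\|_{\gamma,J_2}\le\Lambda\qquad\text{if }|h|\le1\text{ and }\sigma\|Z^{J_3}\|_{\gamma,[0,1]\times J_3}\le1,
\end{equation}
for any initial state. We apply Definition~\ref{D:gate} to the two gates in~(C), with this $\Lambda$, with the radii of $J_2$ and $J_1$, and with $\delta=\kappa\e^3$. This gives two forces of durations $T_1$ and $T_2$. Put
\[
t_1:=1+T_1,\qquad t_2:=t_1+1,\qquad P:=t_2+T_2 .
\]
Let $h_0\in\CC_{P,4\ell}$ vanish on $[0,1]$ and $[t_1,t_2]$, and coincide with the two forces, shifted in time, on $[1,t_1]$ and $[t_2,P]$. Let $\OO$ be the open ball of radius $\kappa\e^4$ centred at $h_0$. We fix $h\in\OO$, $u_0\in X$ and $j\in\Z$.

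\smallskip
\emph{Step 2: definition of $O_j$ and proof of} (a). Let $Z_1:=Z^{J_3}$, and let $Z_2$ be the analogous convolution of the noise in $[t_1,t_2]\times J_3$, with time counted from $t_1$. Let $\hat u=\kappa\hat W$ be the solution issued from $u_0$ and driven by $\xi\I_{J_3}$. We set
\[
f:=\Psi_1(\cdot,\hat W(1)),\qquad y:=\re\Big(\bar d\big[G*(f\I_{J_1})(\ell j)+\e Z_2(1,\ell j)\big]\Big).
\]
Let $\Gamma$ be the intersection of the two events provided by the gates for the pair $J_2\supset J_1$ and of the events
\[
\|Z_i\|_{\gamma,[0,1]\times J_3}\le\e^{-1/2}\quad(i=1,2),\qquad\min_k|y-\theta_{j,k}|\ge2\e^2 .
\]
We define $O_j:=\tau(D_j(y))$ on $\Gamma$ and $O_j:=*$ outside $\Gamma$. This is a measurable function of $u_0$ and of the noise in the cells of $J_3$.

The function $f$ is independent of $Z_2$. Given $f$, the variable $y$ is Gaussian with variance
\[
\e^2\int_0^1\int_{J_3}|G_t(\ell j-x)|^2\,\dd x\,\dd t\ge c\e^2 .
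\]
So the last event fails with probability at most $C\e$. Together with~\eqref{Zmom}, this gives
\[
\pP(\Gamma^{\mathsf c})\le Cn\e^{1/2}+C\e\le\e^{1/3}.
\]
By~\eqref{par}, $\e^{1/3}\le p_0^r$ for small $\e$, which proves (a).

\smallskip
\emph{Step 3: proof of} (b). We work on $\Gamma$. The solutions $u$ and $\hat u$ have the same initial state and the same noise in $J_3$. By~\eqref{hol} and Lemma~\ref{L:loc}, on $J_2$ we have
\[
|u(1)|+|\hat u(1)|\le C,\qquad|u(1)-\hat u(1)|\le Ce^{-cn^2}.
\]
The function $S_1$ does not depend on $\e$. Hence~\eqref{S1} and~\eqref{par} give
\[
|\Psi_1(\cdot,W(1))-f|\le C\rho^{-1}\kappa^{-n_*-1}e^{-cn^2}\le\e^3\qquad\text{on }J_2 .
\]
By~\eqref{hol}, the first gate applies to $u$, so that $|W(t_1)-f|\le2\e^3$ on $J_1$. In view of~(A), we can use Lemma~\ref{L:lin} on $[t_1,t_2]\times J_1$. It gives
\[
\big|W(t_2,x)-G*(f\I_{J_1})(x)-\e Z_2(1,x)\big|\le C\e^3\qquad\text{for }x\in I_j^\rho .
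\]
The function $f$ is confined in every cell. By Lemma~\ref{L:read}, for $x\in I_j^\rho$,
\[
\big|\re(\bar dW(t_2,x))-y\big|\le C\e^3+C_2\rho+\e^{1/2}\rho^\gamma\le\e^2 ,
\]
and $|y|\le C_2+1$. Since $y$ is at distance at least $2\e^2$ from the thresholds, the hypothesis of~(B) holds for $i=2$. By~\eqref{hol} on $[t_1,t_2]$, the second gate applies, and
\[
|W(P)-\Psi_2(\cdot,W(t_2))|\le\e^3\qquad\text{on }I_j .
\]
Now (A) and (B) show that $W(P)$ carries $\tau(D_j(y))=O_j$ in cell $j$.

\smallskip
\emph{Step 4: proof of} (c). Assume that $u_0\in V_i(s(i))$ for $|i-j|\le r$, and put $\mathbf s_i:=(s(i-1),s(i),s(i+1))$. We work on $\Gamma$ and apply Lemmas~\ref{L:read} and~\ref{L:lin} to $\hat W$ with $J=J_3$. For $|i-j|\le1$ and $x\in I_i^\rho$, we obtain
\[
\big|\re(\bar d\hat W(1,x))-y_i(\mathbf s_i)\big|\le|g_1|/8+\e^{1/2}+\e^3\le|g_1|/4 .
\]
The number $y_i(\mathbf s_i)$ is at distance at least $|g_1|/2$ from the thresholds. By (A) and~(B), the function $f$ carries $\tau_1(\mathbf s_i)=s(i)$ in cell $i$. Another application of Lemma~\ref{L:read} gives
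\[
|y-y_j(\mathbf s_j)|\le|g_1|/8+\e^{1/2}<|g_1|/2 .
\]
Hence $D_j(y)=\mathbf s_j$ and $O_j=\tau(s)(j)$. For each $u_0$, this argument is valid outside a null set. Redefining $O_j$ as $*$ wherever the conclusion fails, we obtain (c) without affecting (a) and (b). The proof of Theorem~\ref{T:loc} is complete.\qed

\section{Appendix}

\subsection{Local estimates}

We use the standard interior estimates for $\partial_t-\nu\partial_{xx}$: if $v$ and $\partial_tv-\nu\partial_{xx}v$ are bounded in a parabolic cylinder, then $\partial_tv$ and $\partial_{xx}v$ are locally square integrable, and $v$ satisfies a H\"older bound of order $\gamma$ in any smaller cylinder with the same top.

The first lemma is analogous to the local bounds of~\cite{MW20} for real equations. As there is no maximum principle here, we combine an energy estimate with the doubling argument of~\cite{PQS07}.

\begin{lemma}\label{L:ap}
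Let $J$ be a compact interval and $T,\varrho\in(0,1]$. Let $u,Y$ be continuous on $[0,T]\times J$, with $Y(0)=0$, and assume that $v=u-Y$ satisfies~\eqref{veq} in the interior. Put
\[
M:=\varrho^{-2/q}+\sup|Y|+\sup|h|^{1/(q+1)},
\]
and let $J'$ be the set of points at distance at least $\varrho$ from $\R\setminus J$. Then, for $t\in(0,T]$,
\begin{gather*}
\sup_{J'}|u(t)|\le C\Big(M+\min\big(t^{-1/q},\ \sup_J|u(0)|\big)\Big),\\
\|u(t)\|_{\gamma,J'}\le C_{\varrho,t}M^{q+1}+\|Y(t)\|_{\gamma,J}.
\end{gather*}
The constants do not depend on $J$.
\end{lemma}

\begin{proof}
Let $Q_\lambda:=(-\lambda^2,0]\times(-\lambda,\lambda)$. We first show that $|v(0,0)|\le C$ if $v$ is continuous and
\begin{equation}\label{unit}
\partial_tv=\LL v-\alpha F(v+Y)+h\quad\text{in }Q_1,\qquad|Y|,|h|\le1,
\end{equation}
where $Y$ and $h$ are only measurable.

\emph{Step 1.} We have $\re(\alpha F(v+Y)\bar v)\ge\frac{\alpha_1}2|v|^{q+2}-C$. Let $\chi$ be a cut-off function equal to $1$ on $Q_{1/2}$ and vanishing near the parabolic boundary of $Q_1$. For a large integer $k$, integration by parts and Young's inequality give
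\[
\frac{\dd}{\dd t}\int\chi^k|v|^2\dd x\le C\int\chi^{k-2}|v|^2\dd x-\alpha_1\int\chi^k|v|^{q+2}\dd x+C\le C .
\]
Hence $\int_{|x|<1/2}|v(t)|^2\dd x\le C$ for $t\in[-1/4,0]$.

\emph{Step 2.} Let $\delta(t,x):=\min(1/2-|x|,(t+1/4)^{1/2})$. Let $(t_1,x_1)$ maximize $\delta|v|^{q/2}$ on the closure of $Q_{1/2}$, and put $\mu:=|v(t_1,x_1)|$. It suffices to bound this maximum, so we assume that it exceeds $2$. Then $\mu\ge1$ and $\mu^{-q/2}\le\delta(t_1,x_1)/2$. The function
\[
\tilde v(t,x):=\mu^{-1}v(t_1+\mu^{-q}t,\ x_1+\mu^{-q/2}x)
\]
solves an equation of the form~\eqref{unit}, and satisfies $|\tilde v|\le2^{2/q}$ in $Q_1$ and $|\tilde v(0,0)|=1$. By the H\"older estimate and Step~1,
\[
c\le\int_{|x|<1}|\tilde v(0,x)|^2\dd x\le C\mu^{q/2-2}.
\]
As $q<4$, we get $\mu\le C$, which proves the claim.

\emph{Step 3.} Applying the claim after a rescaling to a cylinder of radius $(M+t^{-1/q})^{-q/2}$, we obtain $|u(t)|\le C(M+t^{-1/q})$ on $J'$. The H\"older bound follows from this estimate, used with $\varrho/2$, and from interior regularity. Finally, let us add $G_t*(u(0)\I_J)$ to $Y$. Then $v$ vanishes at $t=0$ in the interior of $J$. We extend $v$, $Y$ and $h$ by zero to $t<0$, which preserves the equation. Now we can use a cylinder of radius $(M+C\sup_J|u(0)|)^{-q/2}$, and this gives the remaining bound.
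\end{proof}

\begin{lemma}\label{L:gr}
Let $R\ge2$ and $T\le T_0$. Let $w$ be continuous on $[0,T]\times[-R,R]$, and assume that
\[
|w|\le M,\qquad|w(0,\cdot)|\le g,\qquad|\partial_tw-\nu\partial_{xx}w|\le D|w|+g
\]
for some constants $M,g,D\ge0$. Then
\[
|w(t,0)|\le Ce^{CD}\big(g+Me^{-cR^2}\big),\qquad t\in[0,T],
\]
where $C$ and $c$ depend only on $\nu$ and $T_0$.
\end{lemma}

\begin{proof}
We write $\partial_tw-\nu\partial_{xx}w=bw+\tilde g$ with $|b|\le D$ and $|\tilde g|\le g$. Let $\chi$ be a cut-off function supported in $(-R,R)$ and equal to $1$ on $[1-R,R-1]$. Then
\[
(\partial_t-\nu\partial_{xx}-b)(\chi w)=\chi\tilde g+\big(\nu\chi''w-2\nu\partial_x(\chi'w)\big).
\]
Accordingly, $\chi w=w_1+w_2$, where $w_1$ corresponds to the initial state and to $\chi\tilde g$. By Duhamel's formula and Gronwall's inequality, $|w_1|\le Ce^{CD}g$. The kernel $K_t$ of $e^{t\nu\partial_{xx}}$ satisfies
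\[
\int|\partial_x^iK_t(x)|e^{\beta|x|}\dd x\le Ct^{-i/2}e^{C_0\beta^2t},\qquad i=0,1,\quad\beta\ge0 .
\]
Hence the function $m(t):=e^{-C_0\beta^2t}\sup_xe^{-\beta|x|}|w_2(t,x)|$ obeys
\[
m(t)\le CMe^{-\beta(R-1)}+CD\int_0^tm(s)\,\dd s .
\]
We apply Gronwall's inequality and take $\beta=(R-1)/(2C_0T_0)$.
\end{proof}

The next estimate does not depend on the size of the initial state.

\begin{lemma}\label{L:loc}
Let $u$ and $u'$ satisfy the hypotheses of Lemma~\ref{L:ap} on $[0,1]\times[-R,R]$, with the same $Y$ and $h$, both bounded by $1$. If $u(0)=u'(0)$ and $R$ is larger than a constant, then $|u(1,0)-u'(1,0)|\le Ce^{-cR^2}$.
\end{lemma}

\begin{proof}
Let $w:=u-u'$, $t_k:=4^{-k}$, $R_k:=(1-2^{-k/2})R/2$, and
\[
m_k:=\sup_{|x|\le R_k}|w(t_k,x)| .
\]
On $[t_{k+1},t_k]\times[1-R,R-1]$, Lemma~\ref{L:ap} gives $|u|+|u'|\le C4^{k/q}$. Therefore $|\partial_tw-\nu\partial_{xx}w|\le C4^k|w|$ there. We rescale time by $4^{-k}$ and space by $2^{-k}$. Since $2^k(R_{k+1}-R_k)\ge cR2^{k/2}$, Lemma~\ref{L:gr} yields
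\[
m_k\le C_0\big(m_{k+1}+4^{k/q}\exp(-cR^22^k)\big).
\]
The functions $u$ and $u'$ are bounded by some number $M'$. The same lemma, rescaled to $[0,t_k]$, gives $m_k\le CM'\exp(-c4^k)$ for $k$ large in terms of $M'$. So $C_0^km_k\to0$, and
\[
m_0\le\sum_{k\ge0}C_0^{k+1}4^{k/q}\exp(-cR^22^k)\le Ce^{-cR^2}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{P:wp}}

It suffices to work on $[0,1]$. Let $Z=Z^\R$; the case of $Z^J$ is identical. By~\eqref{Zmom} and the Borel--Cantelli lemma, almost surely $\sup_{t\le1}|Z(t,x)|=o(\langle x\rangle^{1/q})$.

We multiply $u_0$ and $Z$ by cut-off functions equal to $1$ on $[-k,k]$. The resulting problem has a bounded continuous local solution $u^k$, by the contraction principle. By Lemma~\ref{L:ap}, this solution is global, and $|u^k(t,x)|=o(\langle x\rangle^{1/q})$ uniformly in $k$ and $t$.

Let $u$ and $u'$ be solutions bounded by $C\langle x\rangle^{1/q}$, with the same $Z$ on $[-R,R]$. Lemma~\ref{L:gr} with $D=CR$ gives
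\[
\sup_{t\le1,\,|x|\le R/2}|u-u'|\le Ce^{CR}\Big(\sup_{|x|\le R}|u(0)-u'(0)|+R^{1/q}e^{-cR^2}\Big).
\]
This implies the convergence of $u^k$, the uniqueness of the solution, and its locally uniform continuity with respect to $u_0$. For $t>0$, Lemma~\ref{L:ap} bounds $u(t,x)$ by a function $o(\langle x\rangle^{1/q})$ that is independent of $u_0$. Hence the continuity holds in $X$. The Markov and Feller properties follow.

Inequality~\eqref{umom} is a consequence of~\eqref{Zmom} and of Lemma~\ref{L:ap} applied on $[t-\min(t_0,1),t]$. It implies tightness, because the sets
\[
\big\{u:\|u\|_{\gamma,[i,i+1]}\le C\langle i\rangle^{1/(2q)}\text{ for all }i\in\Z\big\}
\]
are compact in $X$.\qed

\subsection{Proof of Main Theorem (i)}

A stationary measure exists by the Bogolyubov--Krylov argument. The hypothesis of (i) means that $\re A_0\ge|A_1|$. By~\eqref{DF}, it gives $\re(\alpha(F(z)-F(z'))\overline{(z-z')})\ge0$ for all $z,z'\in\C$.

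Let $w$ be the difference of two solutions driven by the same noise. For $i\in\Z$, let $\varpi(x):=e^{-\beta|x-i|}$ with $\beta^2=2a\nu_1/|\nu|^2$. Then
\begin{align*}
\frac{\dd}{\dd t}\int\varpi|w|^2\dd x&\le\int\varpi\big(-2a|w|^2-2\nu_1|\partial_xw|^2+2\beta|\nu||w||\partial_xw|\big)\dd x\\
&\le-a\int\varpi|w|^2\dd x .
\end{align*}
Using~\eqref{umom} at $t=1$, we get $\E\|w(t)\|^2_{L^2(i,i+1)}\le Ce^{-at}$ for $t\ge1$, uniformly in $i$ and in the initial states. Interpolation with~\eqref{umom} gives
\[
\E\sup_{[i,i+1]}|w(t)|^5\le Ce^{-ct}.
\]
We multiply by $\langle i\rangle^{-5/q}$ and sum over $i$ to obtain $\E\|w(t)\|_X^5\le Ce^{-ct}$. Taking one of the initial states distributed according to a stationary measure, we get the required inequality, and hence uniqueness.\qed

\subsection{Proof of Lemma~\ref{L:res}}

The argument is a version of the method of conditional probabilities, in the spirit of~\cite{B91}. We give each index a colour in $\{1,2,3\}$ according to its class modulo $3$. Each $B_k$ depends on exactly one coordinate of each colour. For $i=0,\dots,3$, let $M_k^i$ be the function of the coordinates of colours at most $i$ obtained by integrating $\I_{B_k}$ over the other coordinates. We construct $\zeta'$ colour by colour, in such a way that
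\begin{equation}\label{ind}
M_k^i(\zeta')\le\beta^{4-i}\qquad\text{for all }k .
\end{equation}
For $i=0$, this is the hypothesis.

Assume that the coordinates of $\zeta'$ of colours less than $i$ are constructed, and let $j$ have colour $i$. Let $N_j$ be the set of values of the $j$-th coordinate for which~\eqref{ind} fails for some $k\in\{j-1,j,j+1\}$. This set depends only on the coordinates of $\zeta'$ already constructed. By Markov's inequality, its measure under the law of $\zeta_j$ is at most $3\beta<1$. If $\zeta_j\notin N_j$, we set $\zeta'_j:=\zeta_j$. Otherwise, we draw $\zeta_j'$ independently from the law of $\zeta_j$ conditioned on the complement of $N_j$. Then~\eqref{ind} holds for $i$. For $i=3$, it says that $\I_{B_k}(\zeta')\le\beta<1$, that is, $\zeta'\notin B_k$.

Conditionally on the previous rounds, the pairs $(\zeta'_j,\I_{\{\zeta_j\in N_j\}})$ of colour $i$ are independent. Within each pair, the two components are independent as well, since $\zeta_j'$ has the same law in both cases. These conditional laws depend only on the earlier coordinates of $\zeta'$. Therefore, given the whole sequence $\zeta'$, the events $\{\zeta_j\in N_j\}$, $j\in\Z$, are independent and have probabilities at most $3\beta$. This completes the proof.\qed

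\end{document}
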